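\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\epsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\x}{x^{(\epsilon)}}
\newcommand{\y}{y^{(\epsilon)}}

\title{Homogenization for Fully Coupled Fast-Slow Flows, including the Lorenz Attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gottwald \& Melbourne raised the problem of homogenization for deterministic fast-slow systems in which the slow variables feed back into the fast dynamics. The general results available in continuous time either exclude feedback or require the fast flow to mix rapidly.

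In this paper, we prove convergence to a stochastic differential equation for fully coupled ODEs with no mixing assumption. The fast dynamics may be any smooth family of nontrivial Axiom~A attractors, or the classical Lorenz attractor with parameters depending on the slow variables. More generally, it may be a family of sectional hyperbolic attractors whose equilibria satisfy an eigenvalue condition. The slow variables have arbitrary dimension, the noise is multiplicative, and the drift and diffusion coefficients are identified.
\end{abstract}

\section{Introduction}

Fast chaotic variables act on slow variables like noise, and homogenization is the limit theorem that makes this precise~\cite{PS}. Melbourne \& Stuart~\cite{MS} proposed to prove such theorems for deterministic flows without any hypothesis on mixing, since mixing rates for flows are hard to obtain and may be absent altogether.

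Gottwald \& Melbourne~\cite{GM} treated discrete time and one-dimensional multiplicative noise, and singled out two further problems. The first, multiplicative noise in higher dimensions, was solved by Kelly \& Melbourne~\cite{KM16,KM17} using rough paths; see also~\cite{CFKMZ,KKM}. Their theory covers Axiom~A flows and the Lorenz attractor. The second problem is \emph{full coupling}. In all the works just cited, the fast variables evolve on their own, so the noise can be constructed first and fed into the slow equation afterwards. With feedback there is no such driving signal.

Here we address the second problem. Consider the fast-slow ODE
\begin{align}\label{eq-ODE}\nonumber
\dot x^{(\eps)}&=\eps^{-1}b(\x,\y)+a(\x,\y),\qquad \x(0)=\xi,\\
\dot y^{(\eps)}&=\eps^{-2}g(\x,\y)+\eps^{-1}h(\x,\y),
\end{align}
where $\x\in\R^d$, $\y\in\R^\ell$, and $a,b,g,h$ are $C^\infty$. The only randomness is in $\y(0)$. Let $\phi_t$ be the \emph{frozen flow} on $\R^d\times\R^\ell$, generated by $\dot x=0$, $\dot y=g(x,y)$. For each $x$ it has a trapping region $U_x$, with maximal invariant set $\Lambda_x$ and physical measure $\mu_x$.

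The closest earlier result is due to Dolgopyat~\cite[Theorem~7]{D}. It gives a diffusion limit for fully coupled maps whose fast part is an Anosov element of an abelian action, such as the time-one map of an Anosov flow, provided that correlations decay rapidly and uniformly in $x$. Dolgopyat \& Liverani~\cite{DL} applied it to coupled geodesic flows. Chernov \& Dolgopyat~\cite{CD} obtained diffusion limits for a billiard model. Engel, Gkogkas \& Kuehn~\cite{EGK} studied coupled ODEs by adding noise to the fast equation, and obtained a weak form of convergence under strong mixing hypotheses. For fully coupled averaging, which concerns a shorter time scale, see Kifer~\cite{Kifer}. We know of no earlier theorem on fully coupled homogenization that covers all Axiom~A attractors, or that covers the Lorenz attractor.

The limiting It\^o SDE is
\begin{equation}\label{eq-SDE}
dX=\sqrt{\Sigma(X)}\,dW+F(X)\,dt,\qquad X(0)=\xi,
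\end{equation}
with coefficients
\begin{align}
\Sigma(x)&=\lim_{t\to\infty}\frac1t\int\Bigl(\int_0^tb\circ\phi_s\,ds\Bigr)^{\otimes2}d\mu_x,\label{eq-Sigma}\\
F(x)&=\int a\,d\mu_x+\lim_{n\to\infty}\int_0^\infty w_n(t)\int(b\cdot\nabla_x+h\cdot\nabla_y)(b\circ\phi_t)\,d\mu_x\,dt.\label{eq-F}
\end{align}
The $w_n$ are compactly supported cutoffs increasing to $1$, defined in Subsection~\ref{sec-def}. They can be omitted whenever the improper integral in $t$ converges. Note that $\nabla_x$ acts on $\phi_t$ as well as on $b$.

Our hypotheses (A1)--(A4) are stated in Section~\ref{sec-fast}. They say that $\Lambda_x$ is sectional hyperbolic, that almost every orbit in $U_x$ equidistributes to $\mu_x$, and that any equilibria in $\Lambda_x$ satisfy an eigenvalue condition of order $Q$.

\begin{thm}\label{thm-main}
Assume (A1)--(A4) for some integer $Q\ge2$, and suppose that $\int b\,d\mu_x=0$ for all $x$.

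(a) The limits \eqref{eq-Sigma} and \eqref{eq-F} exist. Moreover, $\Sigma$ is $C^{Q-1}$ and $F$ is $C^{Q-2}$.

(b) Suppose that $Q\ge3$, or that $\Sigma$ is everywhere positive definite. Then \eqref{eq-SDE} has a unique solution $X$ in law, up to explosion. Let the law of $\y(0)$ be $\mu_\xi$, or any absolutely continuous probability measure on $U_\xi$. If $X$ does not explode, then $\x$ converges weakly to $X$ in $C([0,\infty),\R^d)$ as $\eps\to0$.
\end{thm}

\begin{cor}[Axiom A flows]\label{cor-A}
Assume that the trapping condition (A1) holds and that each $\Lambda_x$ is an Axiom~A attractor consisting of more than one orbit. Then Theorem~\ref{thm-main} applies to every centred $b$, with $Q$ arbitrary. In particular, $\Sigma$ and $F$ are $C^\infty$.
\end{cor}

The flows in Corollary~\ref{cor-A} may mix for some values of $x$ and fail to mix for others.

\begin{cor}[Lorenz attractor]\label{cor-L}
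There are neighbourhoods $\mathcal R$ of $(10,28,\frac83)$ and $U_0$ of the classical Lorenz attractor with the following property. If $(r_1,r_2,r_3):\R^d\to\mathcal R$ is $C^\infty$ and
\[
g(x,y)=\bigl(r_1(x)(y_2-y_1),\;r_2(x)y_1-y_2-y_1y_3,\;y_1y_2-r_3(x)y_3\bigr),
\]
then (A1)--(A4) hold with $U_x=U_0$ and $Q=3$. Hence Theorem~\ref{thm-main} applies to all $a$, $h$ and all centred $b$. Centring is automatic if $b$ is odd under $(y_1,y_2,y_3)\mapsto(-y_1,-y_2,y_3)$.
\end{cor}

\begin{rmk}
(a) Taking $b=0$ yields the fully coupled averaging principle for these flows.

(b) Without feedback, one-dimensional multiplicative noise in continuous time is of Stratonovich type~\cite{GM}, which for $a=0$ means $F=\frac14\Sigma'$. Feedback destroys this. Take $d=1$, $a=h=0$, $g=r(x)g_0(y)$ and $b=b_0(x)v(y)$ with $r,b_0>0$. If $\Sigma_0$ is the asymptotic variance of $v$ under $g_0$, then the formulas in Subsection~\ref{sec-coeff} give
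\[
\Sigma=\Sigma_0b_0^2/r,\qquad F=\tfrac12\Sigma_0b_0(b_0/r)'.
\]
The noise is of It\^o type when $b_0=r$, and of backward It\^o type when $b_0=1$.
\end{rmk}

The proof uses standard pairs and the martingale problem, following Dolgopyat~\cite{D} (see also~\cite{DSL}), together with perturbed test functions~\cite{PSV}. Our norms are modelled on those of Gou\"ezel \& Liverani~\cite{GL}. Averaging over time to control the flow direction is an idea from~\cite{L,BL}, and bounding sums of $C^q$ norms by a topological pressure is familiar from~\cite{GuL}.

The main new ingredient is a growth lemma for the coupled flow that allows equilibria (Theorem~\ref{thm-growth}). An orbit can linger near an equilibrium for an arbitrarily long time while the slow variables keep moving. As a result, the slow variables develop arbitrarily large derivatives along standard pairs. We give each pair a roughness parameter and show that this parameter has a bounded moment of order greater than two. That is enough to discard the pairs that become too rough during the $O(\eps^{-2})$ steps of the evolution.

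The paper is arranged as follows. Section~\ref{sec-fast} contains the hypotheses and the proofs of the corollaries. In Section~\ref{sec-pairs}, we prove the growth lemma. In Section~\ref{sec-frozen}, we deduce estimates for the frozen flows. Theorem~\ref{thm-main} is proved in Section~\ref{sec-proof}, and Section~\ref{sec-conc} lists some open questions.

\section{Hypotheses on the fast flows}\label{sec-fast}

We write $p_t=\phi_tp$, and $D\phi_t$ denotes the derivative along the fibres $\{x\}\times\R^\ell$.

\begin{itemize}
\item[(A1)] There is an open set $U\subset\R^d\times\R^\ell$ with $\phi_t\overline U\subset U$ for all $t\ge1$. Its fibres $U_x$ are nonempty and bounded, locally uniformly in $x$. Set $\Lambda=\bigcap_{t\ge0}\phi_t\overline U$, with fibres $\Lambda_x$.

\item[(A2)] All equilibria in $\Lambda_x$ are hyperbolic. There is a continuous invariant splitting $\R^\ell=E^s_p\oplus E^{cu}_p$, $p\in\Lambda$, with $k=\dim E^{cu}\ge2$. Locally uniformly in $x$, there are $C,c_0>0$ such that for $t\ge0$ and $v,w\in E^{cu}_p$,
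\begin{gather*}
\|D\phi_t|E^s_p\|\,\max\{1,\|(D\phi_t|E^{cu}_p)^{-1}\|\}\le Ce^{-c_0t},\\
|D\phi_tv\wedge D\phi_tw|\ge C^{-1}e^{c_0t}|v\wedge w|.
\end{gather*}

\item[(A3)] For each $x$ there is a probability measure $\mu_x$ such that $t^{-1}\int_0^t\delta_{\phi_s(x,y)}\,ds\to\mu_x$ weakly for Lebesgue almost every $y\in U_x$.

\item[(A4)] If $p\in\Lambda$ is an equilibrium and $z$ is an eigenvalue of $D_yg(p)|E^{cu}_p$, then
\[
\tr\bigl(D_yg(p)|E^{cu}_p\bigr)+Q\operatorname{Re}z>0.
\]
\end{itemize}

Condition (A2) is sectional hyperbolicity~\cite{MPP,MM}. This property is robust, so continuity and local uniformity in $x$ are automatic if it holds for each $\Lambda_x$.

\begin{proof}[Proof of Corollaries~\ref{cor-A} and~\ref{cor-L}]
For an Axiom~A attractor, let $E^{cu}$ be the sum of the flow direction and the unstable bundle. Then (A2) holds, (A3) is the theorem of Bowen \& Ruelle~\cite{BR}, and (A4) is vacuous.

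Tucker~\cite{T} proved that the Lorenz equations have a transitive sectional hyperbolic attractor at the classical parameters, and that it persists under small changes of the parameters. By~\cite[Theorem~B]{APPV}, such an attractor in dimension three has a unique physical measure, whose basin has full Lebesgue measure in the basin of attraction. This gives (A1)--(A3). The only equilibrium in the attractor is the origin. At the classical parameters its eigenvalues on $E^{cu}$ are $-\frac83$ and $\frac12(\sqrt{1201}-11)>11.8$. For $Q=3$, condition (A4) follows from $11.8>4\cdot\frac83$, and it is an open condition. Finally, by uniqueness, $\mu_x$ is invariant under the symmetry of the equations, so odd functions are centred.
\end{proof}

\begin{rmk}
Transitive Anosov flows on a compact manifold $M$ are included. Embed $M$ in $\R^\ell$, lift the vector fields to a tubular neighbourhood using the normal connection, and add a radial contraction to $g$. The slow motion is unchanged.
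\end{rmk}

\subsection{Restriction to bounded slow variables}\label{sec-cut}

Until Subsection~\ref{sec-end}, we fix concentric closed balls $\Omega'\subset\operatorname{int}\Omega$ in $\R^d$ with $\xi\in\Omega'$, and assume that $a=b=0$ for $x\notin\Omega'$. This is achieved by multiplying $a$ and $b$ by a cutoff in $x$, which preserves centring. We replace $U$ and $\Lambda$ by their parts over $\Omega$, so $\Lambda$ is compact. We also cut off all the vector fields outside a large compact set; this does not affect the orbits considered below.

In the fast time $t/\eps^2$, equation \eqref{eq-ODE} defines a flow $\Phi_t=\Phi^\eps_t$ with generator
\[
\cL^\eps=\cL_0+\eps\cL_1+\eps^2\cL_2,\qquad
\cL_0=g\cdot\nabla_y,\quad\cL_1=b\cdot\nabla_x+h\cdot\nabla_y,\quad\cL_2=a\cdot\nabla_x.
\]
We allow $\eps=0$, so that $\Phi^0_t=\phi_t$. Superscripts $x$ and $y$ denote components.

\subsection{Two consequences of sectional hyperbolicity}

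Let $\pi^s_p,\pi^{cu}_p$ be the projections of the splitting, and define the cones
\[
\cC_p(\alpha)=\{v:|\pi^s_pv|\le\alpha|\pi^{cu}_pv|\}.
\]
Every subspace contained in $\cC_p(\alpha)$ extends to a $k$-plane contained in $\cC_p(\alpha)$. Also $g(p)\in E^{cu}_p$, because $D\phi_{-t}g(p)$ is bounded for $t\ge0$.

A \emph{$\delta_0$-propagator along $(p,\tau)$} is a matrix $L=L(\tau)$, where $\dot L=M(t)L$, $L(0)=I$, and $|M(t)-D_yg(p_t)|\le\delta_0$ on $[0,\tau]$. The following routine lemma is proved in Appendix~\ref{sec-app}.

\begin{lemma}\label{lem-lin}
There are $C_0\ge1$, $c>0$, $\beta\in(1,2)$, and an open neighbourhood $V$ in $\Lambda$ of the set of equilibria, with the following properties. The only full orbits in $\overline V$ are equilibria. For each $\eta>0$ there are $\delta_0,C>0$ such that every $\delta_0$-propagator $L$ along $(p,\tau)$ and every $k$-plane $P\subset\cC_p(1)$ satisfy:
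\begin{itemize}
\item[(a)] $L\cC_p(\alpha)\subset\cC_{p_\tau}(C_0e^{-c\tau}\alpha+\eta)$ for $0\le\alpha\le1$.
\item[(b)] $|\det(L|P)|\ge C^{-1}e^{-\eta\tau}J_\tau(p)$, where $J_\tau(p)=|\det(D\phi_\tau|E^{cu}_p)|$. Also, $|Lv\wedge Lw|\ge C^{-1}e^{c\tau}|v\wedge w|$ for $v,w\in P$.
\item[(c)] The induced map $\R^\ell/P\to\R^\ell/LP$ has norm at most
\[
Ce^{-c\tau}/\max\{1,\|(L|P)^{-1}\|\}.
\]
\item[(d)] If $p_t\in\overline V$ for $0\le t\le\tau$, then for some $\lambda=\lambda(p)\ge0$,
\[
\|(L|P)^{-1}\|\le Ce^{\lambda\tau},\qquad|\det(L|P)|\ge C^{-1}e^{(Q\beta\lambda+c)\tau}.
\]
\end{itemize}
\end{lemma}

Let $d_\tau(p,p')=\max_{0\le t\le\tau}|p_t-p'_t|$. A set is \emph{$(\tau,\delta)$-separated} if its points are at mutual $d_\tau$-distance at least $\delta$.

\begin{lemma}\label{lem-count}
Given $\delta,\eta>0$, there is $C>0$ such that for all $\tau\ge0$:
\begin{itemize}
\item[(a)] $\sum_{p\in E}J_\tau(p)^{-1}\le Ce^{\eta\tau}$ for every $(\tau,\delta)$-separated set $E\subset\Lambda$.
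\item[(b)] The set $\{p:p_t\in\overline V\text{ for }0\le t\le\tau\}$ is a union of at most $C$ sets of $d_\tau$-diameter less than $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices to show that $-\log J_1$ has nonpositive topological pressure for $\phi_1|\Lambda$. By the variational principle~\cite{W}, this means that $h_\nu\le\int\log J_1\,d\nu$ for every ergodic $\nu$. Such a measure lives on one fibre. If it is carried by an equilibrium, then $h_\nu=0$ and the inequality follows from (A2). Otherwise, by recurrence, the flow direction has Lyapunov exponent zero. Sectional expansion then forces the other exponents in $E^{cu}$ to be positive. Hence $\int\log J_1\,d\nu$ is the sum of the positive exponents, which bounds $h_\nu$ by Ruelle's inequality~\cite{R}.

(b) By compactness there is $t_*$ such that each orbit segment in question stays within $\delta/4$ of a single equilibrium for $t_*\le t\le\tau-t_*$. Sort the segments according to which elements of a sufficiently fine finite partition contain $p$ and $p_\tau$.
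\end{proof}

\section{Standard pairs for the coupled flow}\label{sec-pairs}

\subsection{Definitions and the growth lemma}\label{sec-def}

We choose constants in the following order. Set $\alpha=1/(8C_0)$ and $\eta=\frac18\min\{c,\alpha/C_0\}$. From now on, ``propagator'' refers to the corresponding $\delta_0$. Next take $\delta\in(0,1)$ small, set $\delta_1=2(4+|g|_\infty)\delta$, and fix a probability density $\kappa\in C_c^\infty(0,\delta)$. Then take $T\ge2$ large, and finally $\eps$ small. In this section, $C$ denotes constants independent of $T$, while $C_T$ may depend on $T$. The symbol $o(1)$ refers to $\eps\to0$ with $T$ fixed.

Choose $\Gamma=\Gamma(T)$ so that $x$ moves by at most $\Gamma\eps/8$ in time $3T$. Let $N=\phi_{t_1}U$, with $t_1\ge1$ so large that every point of $\overline N$ is within $d_{3T}$-distance $\delta$ of $\Lambda$. There is a compact set $N'\subset N$ such that $\Phi_t\overline N\subset N'$ for $t\in[T,3T]$ and all small $\eps\ge0$.

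Let $0=\tau_0<\tau_1<\cdots$ have independent increments with density $\kappa(\cdot-T)$. Set
\[
\bar\tau=\E\tau_1,\qquad w_n(t)=\mathbb P(\tau_n>t),\qquad
K_\eps A=\int\kappa(t)\,A\circ\Phi_{T+t}\,dt.
\]
The $\tau_n$ are merely observation times; they do not alter the ODE.

Put $\sigma=(\beta-1)/(2Q+3)$, $\gamma=\beta-\sigma$ and $e_j=j+\sigma j^2$. Then
\begin{equation}\label{eq-e}
\begin{gathered}
e_i+e_j\le e_{i+j}-\sigma\quad(i,j\ge1),\qquad j\le e_j<j\beta\quad(1\le j\le Q+1),\\
e_{j+1}-e_j\le\gamma-\sigma\quad(0\le j\le Q).
\end{gathered}
\end{equation}
The first inequality ensures that nonlinear terms in the chain rule are of lower order.

A \emph{pair $\vf$ of slope $\alpha'$} consists of a base point $p=(x_p,y_p)\in\Lambda$, an open set $O\subset E^{cu}_p$, smooth maps $G:O\to\Omega$ and $H:O\to E^s_p$, a density $\rho\in C^\infty_c(O)$, and a \emph{roughness} $R\ge1$. Writing $\iota(u)=(G(u),\,y_p+u+H(u))$, we require that
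\begin{equation}\label{eq-pair}
\begin{gathered}
|\iota-p|\le\delta_1,\quad\Lip H\le\alpha',\quad\diam G(O)\le\Gamma\eps,\quad\Lip G\le\eps R^{e_1},\\
|D^{j+1}G|\le\eps R^{e_{j+1}},\quad|D^{j+1}H|\le R^{e_j}\qquad(1\le j\le Q).
\end{gathered}
\end{equation}
The set $O$ need not be connected, and Lipschitz constants refer to all pairs of points of $O$. The density may be signed or vector-valued. We identify $\vf$ with the measure $\vf(A)=\int\rho\cdot A\circ\iota\,du$. We call the pair
\begin{itemize}
\item \emph{standard} if it has slope $\alpha$ and $\iota(O)\subset N$;
\item \emph{inner} if it is standard, $\iota(O)\subset N'$ and $|\iota-p|\le\delta_1/2$;
\item \emph{admissible} if $\eps R^\gamma\le1$.
\end{itemize}
All translates of an inner pair by uniformly small vectors are standard, as long as they lie over $\Omega$. When $\eps=0$, the map $G$ is constant and every pair is admissible.

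The \emph{mass} and the \emph{cost} of a pair are
\[
|\vf|=\int|\rho|\,du,\qquad Z_q(\vf)=\|\rho\|_{C^q}+R^{q\beta}|\rho|_\infty\quad(1\le q\le Q).
\]
Since $\rho$ extends by zero to $E^{cu}_p$ and has bounded support, the interpolation inequalities for $C^q$ norms give
\begin{equation}\label{eq-int}
\|\rho\|_{C^{q-j}}\le CR^{-j\beta}Z_q(\vf)\quad(0\le j\le q),\qquad|\vf|\le CR^{-q\beta}Z_q(\vf).
\end{equation}
Moreover, for every $\vartheta>0$,
\begin{equation}\label{eq-absorb}
\sum_{j=1}^qR^{e_j}\|\rho\|_{C^{q-j}}\le\vartheta Z_q(\vf)+C_\vartheta|\vf|.
\end{equation}
For large $R$ this follows from \eqref{eq-int} and $e_j<j\beta$. For bounded $R$ it follows by interpolating $C^{q-1}$ between $C^q$ and $L^1$.

A \emph{symbol} is a function $m$ of $u$, or of $(u,t)\in O\times(0,\delta)$, with $|D^jm|\le C_TR^{e_j}$ for $0\le j\le Q$. By \eqref{eq-e}, products and smooth functions of symbols are symbols. The map $\iota$ is a symbol, and so is $(G-z)/\eps$ if $z$ is within $C_T\eps$ of $G(O)$. If $\eps R^\gamma\le C_T$, then
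\begin{equation}\label{eq-adm}
\Lip G=o(1),\qquad|D^{j+1}G|\le C_TR^{e_j-\sigma}\quad(0\le j\le Q),
\end{equation}
so $D\iota$ is a symbol too. By \eqref{eq-absorb}, multiplying the density by a symbol with $|m|\le1$ gives
\begin{equation}\label{eq-mult}
Z_q(m\vf)\le2Z_q(\vf)+C_T|\vf|.
\end{equation}

\begin{thm}[Growth lemma]\label{thm-growth}
One can choose $T$ so that the following holds for all small $\eps\ge0$, all $1\le q\le Q$ and every admissible standard pair $\vf$.

(a) For $t\in[T,3T]$, the measure $(\Phi_t)_*\vf$ is a finite sum of inner pairs of total cost at most $C_TZ_q(\vf)$.

(b) Let $m(u,t)$ be a matrix-valued symbol with $|m|\le1$. Then there are inner pairs $\vf_s$, indexed by a measure space, such that
\begin{gather*}
\int\kappa(t)\,(\Phi_{T+t})_*\bigl(m(\cdot,t)\vf\bigr)\,dt=\int\vf_s\,ds,\\
\int Z_q(\vf_s)\,ds\le\tfrac12Z_q(\vf)+C_T|\vf|,\qquad\int|\vf_s|\,ds\le|m|_\infty|\vf|.
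\end{gather*}
If $m=1$ and $\rho\ge0$, then the $\vf_s$ have nonnegative densities.
\end{thm}

\subsection{Transporting and sweeping a pair}

We use two operations. Near an equilibrium, a pair is simply transported by the flow. Away from the equilibria, it is cut into slices transverse to the flow, and each slice sweeps out a new pair as $t$ varies over $(0,\delta)$.

Let $\vf$ be a pair with $\eps R^\gamma\le C_T$ and $\diam G(O)\le\frac34\Gamma\eps$, and let $m$ be a symbol with $|m|\le1$. Suppose that $p\in\Lambda$ and $\tau\in[0,3T]$ satisfy
\[
|\Phi_t\iota(u)-p_t|\le3\delta\qquad\text{for all }u\in O,\ 0\le t\le\tau.
\]
Let $\cJ$ and $\omega_0$ be the suprema of $|\det(L|P)|^{-1}$ and of $\|(L|P)^{-1}\|$, taken over propagators $L$ along $(p,\tau)$ and $k$-planes $P\subset\cC_p(1)$.

\begin{lemma}\label{lem-move}
(I) Suppose that $\vf$ has slope $\alpha$. Then $\vf'=(\Phi_\tau)_*(m\vf)$ is a pair of slope $2C_0e^{-c\tau}\alpha+\eta$. In this case set $\omega=\omega_0$.

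(II) Suppose that $\vf$ is based at $p$, that $p\notin V$, that $\tau\le T$, and that $\vf$ has slope $\alpha'\le\frac12$. Then
\[
\int\kappa(t)(\Phi_{\tau+t})_*(m(\cdot,t)\vf)\,dt=\int_{|s|\le C}\vf'_s\,ds,
\]
where each $\vf'=\vf'_s$ is a pair of slope $C_0e^{-c\tau}(\alpha'+\eta)+\eta$. In this case set $\omega=e^{-c\tau}$.

In both cases $\vf'$ is based at $p_\tau$ and lies within $\delta_1/2$ of it. Its roughness is at most $C_TR$, symbols are carried to symbols, and
\begin{equation}\label{eq-move}
Z_q(\vf')\le C\cJ\max\{\omega^{1/2},\omega^{Q\beta}\}\,Z_q(\vf)+C_T|\vf|.
\end{equation}
\end{lemma}

\begin{proof}
We parametrize the new pair by $\Theta(z)=\Phi_{\tau+t}\iota(u)$, where $z=(u,t)$ ranges over an open subset of a $k$-dimensional affine space. In case~(I), $u\in O$ and $t=0$. In case~(II), $t\in(0,\delta)$ and $u$ lies in the slice $\{u\in O:\langle u,g(p)\rangle=s|g(p)|\}$; the decomposition is then Fubini's theorem. Note that $\cJ$ and $\omega$ lie between $1/C_T$ and $C_T$.

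\smallskip\noindent\emph{Step 1: the image is a graph.}
Consider two $\Phi$-orbits that stay within $\delta_1$ of $p_t$, and whose initial difference satisfies $|\Delta x|=o(1)|\Delta y|$. This relation persists up to time $3T$. Hence, for $\delta$ and then $\eps$ small, $\Delta y$ evolves by a propagator. The same holds for the $y$-components of any subspace of tangent vectors on which $|\Delta x|=o(1)|\Delta y|$. In that case the propagator can be chosen to differ from $D_y\Phi^y_\tau$ by $o(1)$. By \eqref{eq-adm}, these remarks apply to all the secants and tangent planes below.

Let $Y(z)=\Phi^y_t\iota(u)$. In case~(I), the base point of $\vf$ is within $2\delta_1$ of $p$, so the secants of $Y$ lie in $\cC_p(2\alpha)$. In case~(II),
\begin{equation}\label{eq-sec}
Y(z')-Y(z)=(u'-u)+(t'-t)g(p)+H(u')-H(u)+O(\delta|z'-z|),
\end{equation}
with an implied constant independent of $\delta$. Here $g(p)\in E^{cu}_p$ is orthogonal to $u'-u$, and $|g|$ is bounded below on $\Lambda\setminus V$. So for small $\delta$ the secants lie in $\cC_p(\alpha'+\eta)$. In both cases $Y$ is bi-Lipschitz with constant $C$.

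By Lemma~\ref{lem-lin}(a), the secants $\Delta=\Theta^y(z')-\Theta^y(z)$ lie in the cone at $p_\tau$ with the stated slope. Also $|z'-z|\le C_T|\Delta|$. Therefore $\Psi=\pi^{cu}_{p_\tau}(\Theta^y-y_{p_\tau})$ is a diffeomorphism onto an open set $O'$, and its inverse $\psi=(\psi^u,\psi^t)$ is $C_T$-Lipschitz. The new graph is $\iota'=\Theta\circ\psi$, and this defines $G'$ and $H'$. The bounds on $|\iota'-p_\tau|$ and $\diam G'(O')$ follow from the choice of $\delta_1$ and $\Gamma$. Moreover, $|\det D\psi|\le C\cJ$.

\smallskip\noindent\emph{Step 2: contraction modulo the flow.}
We claim that
\begin{equation}\label{eq-key}
|u'-u|\le C\omega|\Delta|+C_T|\Delta|^2,\qquad\text{and hence}\qquad|D\psi^u|\le C\omega.
\end{equation}
In case~(I) this follows from the definition of $\omega_0$. In case~(II), put
\[
w=\partial_tY(z),\qquad v=D\Phi_t^y(\iota(u))\bigl(\iota(u')-\iota(u)\bigr)+(t'-t)w.
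\]
As in \eqref{eq-sec}, the span of $v$ and $w$ lies in $\cC_p(1)$, and $|v\wedge w|\ge|u'-u|/C$. Let $L$ be the propagator that transports this span. The vector $Lw$ is the fast velocity at $\Theta(z)$, so $|Lw|\le C$. By Lemma~\ref{lem-lin}(b),
\[
|u'-u|\le Ce^{-c\tau}|Lv\wedge Lw|\le Ce^{-c\tau}|Lv|.
\]
Taylor's theorem for the smooth map $(\zeta,t)\mapsto\Phi^y_{\tau+t}(\zeta)$ gives $|\Delta-Lv|\le C_T|z'-z|^2$. This proves \eqref{eq-key}.

Write $\Theta^x=G(u)+\eps\,\Xi(\iota(u),t)$, where $\Xi$ is smooth with derivatives bounded by $C_T$. Then
\[
|\Theta^x(z')-\Theta^x(z)|\le\eps\min\{R^{e_1}|u'-u|,\Gamma\}+C_T\eps|\Delta|.
\]
When the quadratic term in \eqref{eq-key} is at most $\omega|\Delta|$, we use the first entry of the minimum. Otherwise $|\Delta|\ge1/C_T$, and we use the second. We obtain
\begin{equation}\label{eq-LipG}
\Lip G'\le\eps(C\omega R^{e_1}+C_T).
\end{equation}

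\smallskip\noindent\emph{Step 3: higher derivatives.}
The maps $D\Theta$ and $(D\Psi)^{-1}$ are symbols. Differentiating $D\psi=(D\Psi)^{-1}\circ\psi$ and using \eqref{eq-e}, we find inductively that $|D^{j+1}\psi|\le C_TR^{e_j}$ for $j\le Q$. So composition with $\psi$ preserves the symbol bounds. In particular, $|D^{j+1}H'|\le C_TR^{e_j}$. We now improve the leading constants.

Let $f=\Theta^x/\eps$ and $2\le j\le Q+1$. (There is nothing to prove about $G'$ when $\eps=0$.) The derivative $D^j(f\circ\psi)$ is a sum of terms $D^if[D^{n_1}\psi,\dots,D^{n_i}\psi]$ with $n_1+\dots+n_i=j$. Those with $i<j$ are at most $C_TR^{e_i+e_{j-i}}\le C_TR^{e_j-\sigma}$. In the term with $i=j$, the contribution of $\Xi$ is at most $C_TR^{e_{j-1}}$, and $G$ depends only on $u$. Hence by \eqref{eq-key},
\begin{equation}\label{eq-DG}
|D^jG'|\le\eps\bigl(C\omega^jR^{e_j}+C_TR^{e_j-\sigma}\bigr).
\end{equation}

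Next let $1\le j\le Q$, and differentiate $\pi^s(\Theta^y-y_{p_\tau})=H'\circ\Psi$ a total of $j+1$ times, with projections taken at $p_\tau$. The terms containing $D^iH'$ with $2\le i\le j$ are at most $C_TR^{e_{i-1}+e_{j+1-i}}\le C_TR^{e_j-\sigma}$. By \eqref{eq-adm}, $D^{j+1}\Theta^y$ equals $D_y\Phi^y_{\tau+t}\,D^{j+1}H$ up to an error of the same size. Thus
\[
D^{j+1}H'=(\pi^s-DH'\pi^{cu})\,D_y\Phi^y_{\tau+t}\,D^{j+1}H[D\psi^u,\dots,D\psi^u]+O(C_TR^{e_j-\sigma}).
\]
Let $P$ be the tangent plane of $Y$ and $L$ its propagator. The map $\pi^s-DH'\pi^{cu}$ has norm at most $C$ and vanishes on $LP$. By Lemma~\ref{lem-lin}(c) and Step~1, its composition with $D_y\Phi^y_{\tau+t}$ has norm at most $C/\|(L|P)^{-1}\|$ for small $\eps$. We bound one factor $D\psi^u$ by $C\|(L|P)^{-1}\|$ and the other $j$ factors by $C\omega$. This gives
\begin{equation}\label{eq-DH}
|D^{j+1}H'|\le C\omega^jR^{e_j}+C_TR^{e_j-\sigma}.
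\end{equation}

Put $\hat\omega=\max\{\omega^{1/2},\omega\}$. Since $j\le e_j\le2j$, we have $\omega^j\le\hat\omega^{e_j}$. Also, $C_TR^{e_j-\sigma}$ is at most $(\hat\omega R)^{e_j}$ plus a constant depending on $T$. So \eqref{eq-LipG}--\eqref{eq-DH} show that \eqref{eq-pair} holds with roughness
\[
R'=C\hat\omega R+C_T.
\]
As $R/C_T\le R'\le C_TR$, symbols are carried to symbols.

\smallskip\noindent\emph{Step 4: the density.}
The new density is $\rho'=\tilde m\,(\rho\circ\psi^u)$, where $\tilde m=(m\circ\psi)|\det D\psi|$ in case~(I), with an extra factor $\kappa\circ\psi^t$ in case~(II). Thus $\tilde m$ is a symbol with $|\tilde m|\le C\cJ$. By \eqref{eq-key},
\begin{gather*}
\|\rho'\|_{C^q}\le C\cJ\omega^q\|\rho\|_{C^q}+C_T\sum_{j=1}^qR^{e_j}\|\rho\|_{C^{q-j}},\\
(R')^{q\beta}|\rho'|_\infty\le C\cJ\hat\omega^{q\beta}R^{q\beta}|\rho|_\infty+C_T|\rho|_\infty.
\end{gather*}
Now \eqref{eq-move} follows from \eqref{eq-absorb}, with $\vartheta$ small depending on $T$.
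\end{proof}

\subsection{Proof of Theorem~\ref{thm-growth}}

We begin with (b). Let $E\subset\Lambda$ be a maximal $(T,\delta)$-separated set. The open $d_T$-balls of radius $2\delta$ about its points cover $\overline N$. Fix a smooth partition of unity subordinate to them. If $\eps>0$, take also a fixed periodic partition of unity on $\R^d$, rescaled so that its supports lie in open sets of diameter $\Gamma\eps/2$. The number of these sets that meet $G(O)$ is bounded in terms of $d$ alone.

Multiply $\rho$ by the two partitions, and restrict $O$ accordingly. The cutoffs are symbols. So $\vf$ becomes a sum of pairs satisfying the bound \eqref{eq-mult}, with at most $C$ pairs for each $p\in E$. For small $\delta$ and $\eps$, the orbits issuing from a pair attached to $p$ stay within $3\delta$ of $p_t$ until time $T+\delta$.

Suppose first that $p_t\in V$ for all $t\in[0,T]$. For each $t\in(0,\delta)$, apply Lemma~\ref{lem-move}(I) with $\tau=T+t$, and integrate against $\kappa$. By Lemma~\ref{lem-lin}(d), the coefficient of $Z_q$ in \eqref{eq-move} is at most $Ce^{-cT}$. By Lemma~\ref{lem-count}(b), there are at most $C$ such points $p$.

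Otherwise, let $T_1\in[0,T]$ be the first time at which $p_t\notin V$, and set $T_2=T-T_1$. Apply Lemma~\ref{lem-move}(I) with $\tau=T_1$ and weight $1$. The resulting slope is at most $\frac12$. Then apply Lemma~\ref{lem-move}(II) at $p_{T_1}$, with $\tau=T_2$ and the transported weight $m$. By Lemma~\ref{lem-lin}(b,d), the product of the two coefficients in \eqref{eq-move} is at most
\[
Ce^{-cT_1}\,e^{(\eta-c/2)T_2}\,J_{T_2}(p_{T_1})^{-1}.
\]
Group these points $p$ by the integer part $n$ of $T_1$. By Lemma~\ref{lem-count}(b), each group splits into at most $C$ classes whose images under $\phi_n$ are $(T-n,\delta)$-separated. By Lemma~\ref{lem-count}(a) and $\eta\le c/8$, the sum of the coefficients is at most
\[
C\sum_{0\le n\le T}e^{-cn}e^{(2\eta-c/2)(T-n)}\le Ce^{-cT/4}.
\]

The total cost is therefore at most $Ce^{-cT/4}Z_q(\vf)+C_T|\vf|$. Every final pair lies in $N'$ and has slope at most $2C_0^2e^{-cT}\alpha+3C_0\eta$. Since $C$ is independent of $T$ and $3C_0\eta\le\frac38\alpha$, we can choose $T$ so that the coefficient is at most $\frac12$ and all final pairs are inner. The statements about mass and positivity are clear from the construction.

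For (a), cut $\vf$ in the same way using $d_{3T}$-balls, and apply Lemma~\ref{lem-move}(I) with $\tau=t$.\qed

\section{Estimates for the frozen flows}\label{sec-frozen}

From now on $T$ is fixed and $C$ may depend on it. Constants are uniform in $x\in\Omega$, and $\theta\in(0,1)$ may increase from line to line. In this section $\eps=0$, observables are smooth, and $D=D_y$. We write
\[
K=K_0,\qquad\bar A(x)=\mu_x(A),\qquad I_nA=\int_0^\infty w_n(t)\,A\circ\phi_t\,dt.
\]
Since $I_nA=\E\int_0^{\tau_n}A\circ\phi_t\,dt$, we have
\begin{equation}\label{eq-In}
I_n=\sum_{l<n}K^lI_1,\qquad\cL_0I_nA=K^nA-A.
\end{equation}
We show that $K^nA\to\bar A$ exponentially fast, together with derivatives, when tested on pairs. This is consistent with the absence of mixing, because $K^n$ averages over a time window of growing length.

\subsection{Transverse derivatives}

Fix $x$. Let $\|A\|_q$ be the supremum of $|\vf(A)|$ over standard pairs in the fibre of $x$ with $Z_q(\vf)\le1$. For $q\ge1$ and $j+q\le Q$, set
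\[
\|A\|_{j,q}=\sum_{i=0}^j\|D^iA\|_{q+i}.
\]
Then $\|A\|_{q+1}\le\|A\|_q\le C|A|_\infty$. These seminorms are multiplied by at most a constant under multiplication by a smooth function. By Theorem~\ref{thm-growth}(a), the same is true under composition with $\phi_t$ for $t\in[T,3T]$. Iterating Theorem~\ref{thm-growth}(b), we see that the measure $\vf\circ K^n$ is a superposition of inner pairs of total cost at most
\begin{equation}\label{eq-iter}
2^{-n}Z_q(\vf)+C|\vf|.
\end{equation}
In particular, $\|K^nA\|_q\le C\|A\|_q$.

\begin{lemma}\label{lem-LY}
For $q\ge1$ and $j+q\le Q$,
\[
\|K^nA\|_{j,q}\le C\theta^n\|A\|_{j,q}+C\sum_{l=0}^n\theta^{n-l}\|K^lA\|_q.
\]
In particular, $\|K^nA\|_{j,q}\le C\|A\|_{j,q}$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $j\ge1$ and $r=q+j$, and let $\vf$ be a standard pair whose density takes values in $(\R^\ell)^{\otimes j}$.

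Let $P$ be the tangent plane at $\iota(u)$, and let $\pi^\perp$ be the orthogonal projection onto $(D\phi_TP)^\perp$. Define $\Pi(u)=(D\phi_T)^{-1}\pi^\perp D\phi_T$. Then $\Pi$ is a symbol and $I-\Pi$ takes values in $P$. By Lemma~\ref{lem-lin}(c), $|D\phi_{T+t}\Pi|$ is at most $e^{-cT}$ times a constant independent of $T$, for $t\in(0,\delta)$. We may assume that $T$ was chosen so that this is at most $\frac12$.

The difference $\rho-\Pi^{\otimes j}\rho$ is a sum of tensors that are tangent to the pair in at least one slot. Their pairings with $D^jKA$ have the form $\int m\rho\cdot\partial_u\bigl((D^{j-1}KA)\circ\iota\bigr)\,du$, with $m$ a symbol. By integration by parts and \eqref{eq-int}, they are at most $CZ_r(\vf)\|D^{j-1}KA\|_{r-1}$. In the remaining term, expand $D^j(A\circ\phi_{T+t})$ by the chain rule, and apply Theorem~\ref{thm-growth}(b) with $m=(D\phi_{T+t}\Pi)^{\otimes j}$ to the leading part. We obtain
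\[
\Bigl|\vf(D^jKA)-\int\vf_s(D^jA)\,ds\Bigr|\le CZ_r(\vf)\bigl(\|KA\|_{j-1,q}+\|A\|_{j-1,q}\bigr).
\]
Since $|m|\le\frac12$, the total mass is at least halved. After $l$ repetitions, the total cost is therefore at most $C(l+1)2^{-l}Z_r(\vf)$. Hence
\[
\|D^jK^nA\|_r\le C\theta^n\|D^jA\|_r+C\sum_{l=0}^n\theta^{n-l}\|K^lA\|_{j-1,q},
\]
and the induction hypothesis completes the proof.
\end{proof}

\subsection{Exponential convergence}

Call a pair \emph{flat} if $H$ is constant and $R=1$. A smooth density supported on a small ball in a fibre of $N$ is a superposition of flat standard pairs, with total cost controlled by its $C^Q$ norm. Each fibre contains a flat standard probability pair of cost at most $C$.

Let $A_r$ denote the convolution of $A$ in $y$ with a smooth probability density at a small scale $r$. Suppose that $\nu$ is a superposition of inner pairs of total $Z_q$-cost at most $M$, or a weak limit of such measures in one fibre. Integrating $DA$ over translates of the pairs gives
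\begin{equation}\label{eq-moll}
|\nu(A-A_r)|\le CMr\|DA\|_q.
\end{equation}

\begin{lemma}\label{lem-weak}
As $n\to\infty$, $\vf\circ K^n-\vf(1)\mu_x\to0$ weakly, uniformly over $x\in\Omega$ and over standard pairs in the fibre of $x$ with $Z_2(\vf)\le1$.
\end{lemma}

\begin{proof}
Let $x_i\to x$ and $n_i\to\infty$, and let $\vf_i$ be standard pairs over $x_i$ of bounded cost. Suppose that $\nu_i=\vf_i\circ K^{n_i}$ converges weakly to $\nu$. We claim that $\nu=\nu(1)\mu_x$.

The logarithmic derivative of $\kappa^{*n}$ is a conditional expectation of the average of $n$ independent centred integrable random variables, each distributed as $\kappa'/\kappa$. Hence $|(\kappa^{*n})'|_{L^1}\to0$. Integrating by parts in time, we get $\nu_i(\cL_0A)\to0$. So $\nu$ is invariant.

Let $B=I_nA/(n\bar\tau)$. By \eqref{eq-In} and Lemma~\ref{lem-LY}, $\|DB\|_2\le C_A$, uniformly in $n$ and in the fibre. Apply \eqref{eq-moll} to $\nu_i$ and let $i\to\infty$. Since $\nu(B)=\nu(A)$, we obtain
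\[
|\nu(A)-\nu(B_r)|\le C_Ar.
\]
By (A3), $B\to\mu_x(A)$ boundedly and almost everywhere on $U_x$ as $n\to\infty$. Thus $\nu(B_r)\to\nu(1)\mu_x(A)$. Letting $r\to0$ proves the claim.

Applied to flat probability pairs, the claim shows first that $\vf\circ K^n\to\mu_x$ for each $x$. A diagonal argument then shows that $x\mapsto\mu_x$ is continuous. The lemma now follows from the claim by compactness.
\end{proof}

In particular, $|\bar A|\le C\|A\|_Q$, and \eqref{eq-moll} holds for $\mu_x$ with $M=C$.

\begin{prop}\label{prop-gap}
If $j,q\ge1$ and $j+q\le Q$, then $\|K^nA-\bar A\|_{j,q}\le C\theta^n\|A\|_{j,q}$.
\end{prop}

\begin{proof}
It suffices to show that $\|K^nA\|_q\to0$, uniformly over $x$ and over $A$ with $\bar A=0$ and $\|A\|_{1,q}\le1$. Indeed, Lemma~\ref{lem-LY} then shows that some power of $K$ halves $\|\cdot\|_{j,q}$ on centred functions.

Let $Z_q(\vf)\le1$ and $s\in(0,1)$. If $R>1/s$, then $|\vf|\le Cs$ by \eqref{eq-int}. So $|\vf(K^nA)|\le2^{-n}+Cs$ by \eqref{eq-iter}.

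Suppose that $R\le1/s$. Restrict $\rho$ to the points at distance more than $2s$ from the complement of $O$, and mollify at scale $s$. This gives $\rho_1\in C_c^\infty(O)$ with $|\rho-\rho_1|_\infty\le Cs$. The corresponding decomposition $\vf=\vf_1+\vf_2$ satisfies
\[
Z_{q+1}(\vf_1)\le C_s,\qquad Z_q(\vf_2)\le C_s,\qquad|\vf_2|\le Cs.
\]
Put $\nu=\vf_1\circ K^n-\vf_1(1)\mu_x$. By \eqref{eq-iter} and \eqref{eq-moll},
\[
|\vf(K^nA)|\le2^{-n}C_s+Cs+C_sr+|\nu(A_r)|.
\]
Testing against flat pairs shows that $A_r$ has $C^1$ norm at most $C_r$ near $N'$. So the last term tends to zero uniformly, by Lemma~\ref{lem-weak}. Choose $s$ small, then $r$ small, then $n$ large.
\end{proof}

\subsection{Derivatives in the slow variables}

For functions $A(x,y)$ and $0\le j\le Q-1$, define
\[
|A|_j=\sup_{x\in\Omega}\|A\|_{j,Q-j},\qquad[A]_j=\sum_{i=0}^j|\partial_x^iA|_{j-i}.
\]
Both quantities increase with $j$. A first order differential operator in $(x,y)$ with smooth coefficients is bounded from $[\,\cdot\,]_j$ to $[\,\cdot\,]_{j-1}$.

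\begin{prop}\label{prop-x}
For every smooth $A$ and $0\le j\le Q-1$,
\[
\|\bar A\|_{C^j}\le C[A]_j,\qquad[K^nA-\bar A]_j\le C_A\theta^n.
\]
\end{prop}

\begin{proof}
Regard $K$ as a family of operators on functions of $y$, and let $K^{(i)}$ be its $i$th derivative in $x$. For $i\ge1$, $K^{(i)}A$ is an integral over $t$ of the functions $(D^rA)\circ\phi_{T+t}$, $1\le r\le i$, with smooth coefficients. So $K^{(i)}$ annihilates constants, and $|K^{(i)}A|_{j-i}\le C|A|_j$.

Fix $i\le j$. By the Leibniz rule, $\partial_x^iK^nA$ is a linear combination of terms $K^{n_0}B$, where
\[
B=K^{(i_1)}K^{n_1}\cdots K^{(i_r)}K^{n_r}\partial_x^{i_0}A.
\]
Here $i_0+\dots+i_r=i$, with $i_1,\dots,i_r\ge1$, and $n_0+\dots+n_r=n-r$. The coefficients do not depend on $n_0,\dots,n_r$. Put $l=n_1+\dots+n_r$.

Each of $K^{n_1},\dots,K^{n_r}$ acts in a seminorm $|\cdot|_{j'}$ with $j'\ge1$, and is followed by an operator that annihilates constants. By Proposition~\ref{prop-gap},
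\[
|B|_{j-i}\le C\theta^l[A]_j.
\]
Hence the corresponding series of the means $\bar B$, over all $n_1,\dots,n_r\ge0$, converges uniformly and exponentially fast. Its sum $A_i(x)$ is bounded by $C[A]_j$.

If $j>i$, then Proposition~\ref{prop-gap} gives $|K^{n_0}B-\bar B|_{j-i}\le C_A\theta^n$. If $j=i$, we use in addition the crude bound $|B|_1\le C\|B\|_{C^1}\le C_AM^l$, valid for some constant $M$. It gives
\[
|K^{n_0}B-\bar B|_0\le C_A\min\{\theta^l,\theta^{n_0}M^l\},
\]
which is again exponentially small in $n$. The number of terms is polynomial in $n$, so
\[
|\partial_x^iK^nA-A_i|_{j-i}\le C_A\theta^n.
\]

Finally, test against a flat probability pair that is standard in all fibres near a given one. The resulting smooth functions of $x$ converge to $\bar A$, and their $i$th derivatives converge uniformly to $A_i$. Hence $A_i=\partial_x^i\bar A$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

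\subsection{The coefficients}\label{sec-coeff}

Let $\chi_n=I_nb$. Since $I_1b$ is centred, \eqref{eq-In} and Proposition~\ref{prop-x} give
\begin{equation}\label{eq-chi}
[\chi_n-\chi_l]_{Q-1}\le C\theta^l\qquad(n\ge l).
\end{equation}
By Proposition~\ref{prop-x} again, the limits
\[
\Sigma(x)=\lim_{n\to\infty}\mu_x(b\otimes\chi_n+\chi_n\otimes b),\qquad
F(x)=\mu_x(a)+\lim_{n\to\infty}\mu_x(\cL_1\chi_n)
\]
exist in $C^{Q-1}$ and $C^{Q-2}$ respectively. The second formula is \eqref{eq-F}.

To verify \eqref{eq-Sigma}, we may assume by polarization that $b$ is scalar. Let $S_t=\int_0^tb\circ\phi_s\,ds$. By invariance, $\mu_x(S_t^2)=2\int_0^t\mu_x(bS_s)\,ds$. Splitting this integral at the times $\tau_l$ gives
\[
\E\,\mu_x(S_{\tau_n}^2)=2\sum_{l<n}\int_0^\infty w_1(s)\,\mu_x\bigl(b\,(\chi_l+K^lS_s)\bigr)\,ds=n\bar\tau\,\Sigma(x)+O(1).
\]
Since $\tau_n-n\bar\tau$ is $O(n^{1/2})$ in $L^2$ and $b$ is bounded, it follows that $\mu_x(S_t^2)\le Ct$. This in turn shows that $S_{\tau_n}-S_{n\bar\tau}$ is $O(n^{1/4})$ in $L^2$, and \eqref{eq-Sigma} follows. In particular, $\Sigma$ is positive semidefinite.

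\subsection{Perturbed test functions}

Now let $\eps>0$, and write $\cA f=F\cdot\nabla f+\frac12\Sigma:\nabla^2f$. Let $\|B\|_{(\eps)}$ be the supremum of $|\vf(B)|$ over inner pairs of the coupled system with $G(O)\subset\Omega'$ and $Z_Q(\vf)\le1$.

The estimates of Section~\ref{sec-frozen} concern pairs lying in a single fibre. We transfer them to the coupled system by mollifying in $x$ at scale $\eps$. For $\zeta\in C_c^\infty(\R^d)$, write $\zeta_\eps(x)=\eps^{-d}\zeta(x/\eps)$.

\begin{lemma}\label{lem-transfer}
Given $\zeta$ and a smooth function $m(x,y,z)$, there is $C$ such that for all small $\eps$ and all continuous $B$,
\[
\Bigl\|\int\zeta_\eps(x-z)\,m(x,y,z)\,B(z,y)\,dz\Bigr\|_{(\eps)}\le C|B|_0.
\]
\end{lemma}

\begin{proof}
Let $\vf$ be an inner pair. The pairing equals $\eps^{-d}\int\vf_z(B)\,dz$, where $\vf_z$ is obtained from $\vf$ by multiplying $\rho$ by $\zeta((G-z)/\eps)\,m(\iota,z)$ and then replacing $G$ by the constant $z$. This vanishes unless $z$ lies in a ball of radius $C\eps$. For such $z$ the multiplier is a symbol. So $\vf_z$ is a standard pair for the frozen flow, with $Z_Q(\vf_z)\le CZ_Q(\vf)$.
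\end{proof}

\begin{prop}\label{prop-test}
For each $f\in C_c^\infty(\R^d)$ there are smooth functions $f^\eps(x,y)$ such that, as $\eps\to0$,
\[
|f^\eps-f|_\infty\to0,\qquad\|\eps^{-2}\cL^\eps f^\eps-\cA f\|_{(\eps)}\to0.
\]
\end{prop}

\begin{proof}
Let $M_\eps$ be convolution in $x$ with $\zeta_\eps$, where $\zeta$ is an even probability density. Fix integers $l,l'$, and let $n$ be the integer part of $\eps^{-1/2}$. Define
\[
B=b\cdot\nabla f,\qquad u_l=\chi_l\cdot\nabla f,\qquad v=u_n-u_l,\qquad B_l=\cL_2f+\cL_1u_l,
\]
and set
\[
f^\eps=f+\eps u_l+\eps M_\eps v+\eps^2I_{l'}B_l.
\]
Since $|u_n|_\infty\le Cn$, we have $|f^\eps-f|_\infty\to0$. By \eqref{eq-In}, uniformly in $(x,y)$,
\begin{equation}\label{eq-smooth}
\cL^\eps\bigl(f+\eps u_l+\eps^2I_{l'}B_l\bigr)=\eps K^lB+\eps^2K^{l'}B_l+O_{l,l'}(\eps^3).
\end{equation}

For the remaining term,
\begin{align*}
\cL^\eps M_\eps v-M_\eps\cL_0v={}&\int\zeta_\eps(x-z)\bigl(g(x,y)-g(z,y)\bigr)\cdot\nabla_yv(z,y)\,dz\\
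&+\eps(b+\eps a)\cdot M_\eps\nabla_xv+\eps h\cdot M_\eps\nabla_yv.
\end{align*}
Write $g(x,y)-g(z,y)$ as a smooth matrix applied to $x-z$. Then each term on the right is $\eps$ or $\eps^2$ times an expression covered by Lemma~\ref{lem-transfer}. By \eqref{eq-chi}, the right-hand side is at most $C\eps[v]_1\le C\eps\theta^l$ in $\|\cdot\|_{(\eps)}$.

Next, $M_\eps\cL_0v=M_\eps K^nB-M_\eps K^lB$. Since $B$ is centred, $\|M_\eps K^nB\|_{(\eps)}\le C\theta^n=o(\eps)$. Since $\zeta$ is even, $M_\eps K^lB=K^lB+O_l(\eps^2)$ uniformly. So the term $\eps K^lB$ in \eqref{eq-smooth} is cancelled.

The function $K^{l'}B_l-\cA f$ is continuous and independent of $\eps$, so it differs from its mollification by $o(1)$. Using Lemma~\ref{lem-transfer} and Proposition~\ref{prop-x}, we conclude that
\[
\limsup_{\eps\to0}\|\eps^{-2}\cL^\eps f^\eps-\cA f\|_{(\eps)}\le C\theta^l+C_l\theta^{l'}+C|\bar B_l-\cA f|_\infty.
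\]
By Subsection~\ref{sec-coeff}, $\bar B_l\to\cA f$ uniformly. Choose $l$ large and then $l'$ large. A diagonal argument finishes the proof.
\end{proof}

\subsection{The martingale problem}

\begin{prop}\label{prop-mart}
Suppose that the law of $(\x(0),\y(0))$ is a convex combination of standard probability pairs over $\Omega'$, whose mean $Z_Q$-cost is bounded uniformly in $\eps$. Then the laws of $\x$ are relatively compact as $\eps\to0$, and every limit point solves the martingale problem for $\cA$.
\end{prop}

\begin{proof}
Let $z_0$ be the initial point, take the times $\tau_n$ independent of $z_0$, and put $z_n=\Phi_{\tau_n}z_0$. The decomposition in Theorem~\ref{thm-growth}(b), with $m=1$, is obtained from partitions of unity and Fubini's theorem. At each step, draw the labels of the partitions with the probabilities they assign to $z_n$, and record the index $s$ of the resulting pair. On an enlarged probability space, this gives a filtration $\mathcal F_n$ and probability pairs $\vf_n$ such that $\vf_n$ is the conditional law of $z_n$ given $\mathcal F_n$. Given $\mathcal F_n$, the next pair is $\vf_s/|\vf_s|$ with probability $|\vf_s|\,ds$.

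We stop at the first index $n_*$ for which $\vf_n$ is not admissible. By Theorem~\ref{thm-growth}(b),
\begin{equation}\label{eq-cost}
\sup_n\E\bigl(Z_Q(\vf_n)1_{\{n\le n_*\}}\bigr)\le C.
\end{equation}
By \eqref{eq-int}, an inadmissible probability pair has cost at least $C^{-1}\eps^{-Q\beta/\gamma}$. Hence $\mathbb P(n_*=n)\le C\eps^{Q\beta/\gamma}$. Since $Q\beta/\gamma>2$,
\begin{equation}\label{eq-kill}
\mathbb P(n_*\le t\eps^{-2})\to0\qquad\text{for every }t>0.
\end{equation}

Let $\hat x_n$ be the mean of $x$ under $\vf_n$. It is within $\Gamma\eps$ of the slow component of $z_n$. For $f\in C_c^\infty(\R^d)$, put $Y_n=\vf_n(K_\eps f^\eps)$. Then $Y_n=f(\hat x_n)+o(1)$ uniformly. For $n<n_*$,
\[
\E(Y_{n+1}|\mathcal F_n)-Y_n=\vf_n(K_\eps^2f^\eps-K_\eps f^\eps)
=\int(w_2-w_1)(t)\,\vf_n\bigl((\cL^\eps f^\eps)\circ\Phi_t\bigr)\,dt.
\]
The weight $w_2-w_1$ is nonnegative, is supported in $[T,3T]$, and has integral $\bar\tau$. By Theorem~\ref{thm-growth}(a) and Proposition~\ref{prop-test}, the right-hand side equals
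\[
\eps^2\bar\tau\,\cA f(\hat x_n)+o(\eps^2)Z_Q(\vf_n).
\]
By \eqref{eq-cost}, the sum of the absolute errors over $O(\eps^{-2})$ steps tends to zero in $L^1$.

Define $X_\eps(t)=\hat x_{n\wedge n_*}$, where $n$ is the integer part of $t/(\eps^2\bar\tau)$. We have shown that
\[
f(X_\eps(t))-\int_0^{t\wedge\eps^2\bar\tau n_*}\cA f(X_\eps(s))\,ds
\]
is a martingale plus a remainder whose supremum on bounded time intervals tends to zero in $L^1$. The function $\cA f$ is bounded and $X_\eps$ takes values in a compact set. These facts imply relative compactness in the Skorokhod space~\cite[Chapter~3, Theorems~9.1 and~9.4]{EK}. The jumps of $X_\eps$ are $O(\eps)$, so limit points are continuous. By \eqref{eq-kill} and the continuity of $\cA f$, they solve the martingale problem.

Finally, $\x(t)=\hat x_n+O(\eps)$ when $\eps^2\tau_n\le t<\eps^2\tau_{n+1}$ and $n\le n_*$. By the law of large numbers for $\tau_n$, the processes $\x$ and $X_\eps$ have the same limit points.
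\end{proof}

\subsection{Completion of the proof}\label{sec-end}

We first check that the conclusion of Proposition~\ref{prop-mart} holds for the initial conditions in Theorem~\ref{thm-main}.

Suppose that $\y(0)$ has a smooth density with compact support in $U_\xi$. After the fixed fast time $t_1+1$, the law of the solution is carried by a graph $x=\xi+\eps G_\eps(y)$ in $N$. The function $G_\eps$ and the density in $y$ are smooth, uniformly in $\eps$. Cut this measure into small balls, and foliate each ball by translates of $E^{cu}_p$ for a nearby $p\in\Lambda$. This produces standard pairs of bounded roughness and bounded mean cost. The shift of slow time by $O(\eps^2)$ is immaterial. General absolutely continuous laws follow by approximation in total variation.

For $\mu_\xi$, take a flat probability pair $\vf$ over $\xi$. By Lemma~\ref{lem-weak}, $\vf\circ K^n\to\mu_\xi$. By \eqref{eq-iter}, these measures satisfy the hypothesis of Proposition~\ref{prop-mart} uniformly in $n$. For fixed $\eps$, the path $\x$ depends continuously on the initial point. So we can choose $n=n(\eps)$ such that the path laws for $\vf\circ K^n$ and for $\mu_\xi$ are within $\eps$ in the Prokhorov metric.

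It remains to remove the cutoff of Subsection~\ref{sec-cut}. On an open set where the cutoff equals $1$, it does not affect \eqref{eq-Sigma} or \eqref{eq-F}. The value of $F$ there is also independent of the choices of $\Omega$, $T$ and $\kappa$. Indeed, two choices give two generators whose martingale problems are solved by the same limit point, until it leaves a neighbourhood of the starting point $\xi$. Differentiating at $t=0$ shows that the generators agree at $\xi$, which is arbitrary. This proves part~(a).

If $Q\ge3$, then $F$ is $C^1$ and $\Sigma$ is $C^2$, so $F$ and $\sqrt\Sigma$ are locally Lipschitz~\cite[Theorem~5.2.3]{SV}. Otherwise $F$ is continuous, and $\Sigma$ is continuous and positive definite. In either case the martingale problem, stopped on leaving a ball, has a unique solution~\cite[Chapters~6, 7 and~10]{SV}.

Take the cutoff equal to $1$ near the closed ball of radius $r$ about $\xi$. Every limit point of the cut-off processes then agrees in law with $X$ until it leaves this ball. The cut-off and original solutions of \eqref{eq-ODE} coincide until they leave it. Since $X$ does not explode, the probability that it reaches distance $r$ by a given time tends to zero as $r\to\infty$. Hence $\x$ converges weakly to $X$, as in~\cite[Lemma~11.1.1]{SV}. This proves part~(b).\qed

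\section{Conclusions}\label{sec-conc}

We have extended the programme of~\cite{MS,GM} to fully coupled flows, for its two basic classes of examples. Theorem~\ref{thm-main} allows:
\begin{itemize}
\item[1.] Feedback from the slow variables at leading order in the fast equation.
\item[2.] Fast flows that mix slowly or not at all.
\item[3.] Attractors containing equilibria, including the classical Lorenz attractor.
\item[4.] Multiplicative noise in any dimension, which may be degenerate when $Q\ge3$.
\end{itemize}

The theorem does not cover every sectional hyperbolic attractor. In dimension three, let $\lambda_u$ and $-\lambda_w$ be the unstable and weak stable eigenvalues of an equilibrium. Condition (A4) with $Q=2$ reads $\lambda_u>3\lambda_w$, whereas sectional hyperbolicity gives only $\lambda_u>\lambda_w$. We do not know whether homogenization holds throughout the intermediate range. We have also not attempted to lower the smoothness of the coefficients or to find a rate of convergence.

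\appendix
\section{Proof of Lemma~\ref{lem-lin}}\label{sec-app}

Write $L(t)P$ as the graph of a linear map $S(t):E^{cu}_{p_t}\to E^s_{p_t}$. If $M(t)=D_yg(p_t)$, then (A2) gives $|S(t)|\le C_0e^{-c_0t}|S(0)|$ for some $C_0\ge1$. Fix a large block length $t_0$. By compactness, the same bound holds on $[0,t_0]$ for every $\delta_0$-propagator, up to an additive error that vanishes as $\delta_0\to0$. Iterating over blocks gives
\[
|S(t)|\le C_0e^{-c_0t/2}|S(0)|+\eta'\qquad(t\ge0),
\]
where $\eta'\to0$ as $\delta_0\to0$. This proves (a).

It also shows that, after a bounded time, $L(t)P$ is as close to $E^{cu}_{p_t}$ as we wish. The quantities in (b)--(d) are submultiplicative or supermultiplicative in the required direction, and on each block they are continuous in the propagator and the plane. So it suffices to verify the inequalities strictly, with $C=1$, for $L=D\phi_{t_0}$ and $P=E^{cu}$. For (b) and (c), this follows from (A2) if $c<c_0/2$ and $t_0$ is large.

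For (d), consider an equilibrium $p$. Let $\lambda_*$ be the maximum of $0$ and the numbers $-\operatorname{Re}z$, where $z$ ranges over the eigenvalues on $E^{cu}_p$. The trace on $E^{cu}_p$ is positive by (A2), so it exceeds $Q\lambda_*$ by (A4). The set of equilibria is compact. Hence there are $\beta\in(1,2)$ and a small $c>0$ such that, with $\lambda=\lambda_*+c$, the trace exceeds $Q\beta\lambda+c$ at every equilibrium. Moreover,
\[
\|(D\phi_t|E^{cu}_p)^{-1}\|\le C(1+t)^ke^{\lambda_*t}
\]
uniformly over equilibria. So for large $t_0$, both inequalities in (d) hold strictly on one block at the equilibria, and hence on a neighbourhood $\overline V$ of them.

The equilibria are hyperbolic, so they are isolated in their fibres and vary continuously with $x$. We can therefore shrink $V$ so that every orbit segment in $\overline V$ stays near a single equilibrium, and $\overline V$ contains no other full orbits.\qed

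\end{document}
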